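\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathcal{X}}
\newcommand{\ph}{\varphi}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\pris}{\mathrm{pris}}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}
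\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\colim}{colim}

\title[Schematization over $\delta$-rings]{The schematization problem over $\delta$-rings\\ and integral crystalline homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a simply connected derived $\delta$-algebra of finite type over a regular $\delta$-ring $R$ has a functorial Postnikov tower, whose homotopy groups are finitely generated $R$-modules. They compute the homotopy sheaves of the associated affine stack, by a formula which extends, locally at $p$, To\"en's formula for the schematization of a space. This gives integral crystalline homotopy groups and Breuil--Kisin homotopy groups for smooth proper varieties whose first de Rham cohomology group vanishes in characteristic $p$. We use them to extend the comparison theorem of Bhatt, Morrow and Scholze from cohomology to homotopy groups, torsion included.
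\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In \emph{Pursuing stacks} \cite{Gr}, Grothendieck looks for a notion of homotopy type over an arbitrary commutative ring $R$, and asks whether its homotopy groups should be $R$-modules. Such a theory would do more than describe spaces algebraically. The cohomology theories of algebraic geometry have coefficients in rings such as the Witt vectors, and it would provide homotopy groups with the same coefficients.

Two parts of this programme are well understood. The first concerns spaces. To\"en associates an affine stack with a space $X$ in \cite{To1}. He proves in \cite{To2} that, for $X$ simply connected of finite type, its homotopy sheaves are $\pi_n(X)\otimes\HH$, where $\HH$ is the group scheme of Witt vectors fixed by the Frobenius maps. These sheaves are not $\OO$-modules. Fully faithful models are obtained from binomial rings \cite{Ek,Hor,KSZ,An}, but these require Frobenius to be the identity, which already excludes the crystalline cohomology of $\mathbb{P}^1$. The second part concerns fields of characteristic zero, where Sullivan's minimal models \cite{Su} apply. Rational crystalline homotopy theory, and the $p$-adic Hodge theory of rational homotopy groups, are developed in \cite{KH,Ol,Pr,HW}. All torsion is lost there. To our knowledge there has been no integral theory of crystalline homotopy groups, and hence no analogue for homotopy groups of the integral comparison theorem of \cite{BMS}.

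\medskip

In this paper we construct such a theory. Fix a prime $p$. The structure common to cochains, crystalline cohomology and prismatic cohomology is that of a derived $\delta$-ring, and we show that it suffices to define homotopy groups which are modules over the base. We call a $\delta$-$\ZZ_{(p)}$-algebra $R$ \emph{regular} if it is a $p$-torsion free regular noetherian ring of finite dimension and its Frobenius $\ph$ is flat. A \emph{$V$-module} is a finitely generated $R$-module $N$ with a linear map $V:N\to\ph^*N$. A \emph{simply connected $\delta$-algebra} is an augmented derived $\delta$-$R$-algebra $A$ whose augmentation ideal $\bar A$ is represented by a complex of finite projective modules in cohomological degrees $\geq 2$.

\begin{thm}\label{tA}
Let $R$ be a regular $\delta$-ring and $A$ a simply connected $\delta$-algebra over $R$. There are $V$-modules $\pi_n(A)$, $n\geq2$, contravariant in $A$, with the following properties.
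\begin{enumerate}
\item On flat $R$-algebras, the fpqc homotopy sheaves of the affine stack $\Spec A$ are
$$\pi_n(\Spec A)\simeq\ker\big(F-V:\pi_n(A)\otimes_R\WW\longrightarrow\ph^*\pi_n(A)\otimes_R\WW\big),$$
where $\WW$ is the sheaf of $p$-typical Witt vectors and $F$ its Frobenius.
\item If $X$ is a pointed simply connected space of finite type, then $\pi_n(C^*(X,R))\simeq\pi_n(X)\otimes R$, with $V$ the canonical isomorphism. If $R$ is a field, then $\pi_n(A)$ is dual to the space of generators of degree $n$ of the minimal model of $A$.
\item The first non-zero $\pi_n(A)$ is the first non-zero homology module of the dual of $\bar A$. A morphism inducing isomorphisms on all $\pi_n$ is an equivalence.
\item If $R\to R'$ is a morphism of regular $\delta$-rings of flat dimension $\leq1$, there are exact sequences of $V$-modules, with $\pi_1=0$,
$$0\longrightarrow\pi_n(A)\otimes_RR'\longrightarrow\pi_n(A\otimes_RR')\longrightarrow\Tor_1^R(\pi_{n-1}(A),R')\longrightarrow0.$$
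\end{enumerate}
\end{thm}

For $R=\ZZ_{(p)}$, points (1) and (2) together are To\"en's formula, restricted to flat $\ZZ_{(p)}$-algebras. In general, (1) gives a positive complement to his negative answer to Grothendieck's question. The homotopy sheaves need not be $\OO$-modules, but a fixed formula produces them from canonical coherent $\OO$-modules.

Now let $k$ be a perfect field of characteristic $p$ and $W=\WW(k)$. Let $K$ be a complete discretely valued field of characteristic zero with residue field $k$ and absolute ramification index $e$, let $C$ be a completed algebraic closure of $K$, and let $\fS=W[[u]]$ be the Breuil--Kisin prism attached to a uniformizer. We write $\pi_n^\et$ for the homotopy groups of the $p$-completed \'etale homotopy type. For a simply connected complex variety $Z$ these are the groups $\pi_n(Z(\mathbb{C}))\otimes\ZZ_p$. We write $\ell$ for length.

\begin{thm}\label{tB}
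Let $X$ be a pointed, smooth, proper, geometrically connected $k$-scheme with $H^1_{\mathrm{dR}}(X/k)=0$. For $n\geq2$, consider the finitely generated $W$-module
$$\pi_n^\crys(X):=\pi_n(R\Gamma_\crys(X/W)).$$
\begin{enumerate}
\item If $k$ is algebraically closed, then $\pi_n^\crys(X)^{V=1}\simeq\pi_n^\et(X)$.
\end{enumerate}
Suppose that $X$ is the special fibre of a pointed smooth proper $\OO_K$-scheme $\fX$.
\begin{enumerate}\setcounter{enumi}{1}
\item There is a functorial Breuil--Kisin module $\pi_n^\pris(\fX)$, underlying a prismatic $F$-crystal in perfect complexes, with a Frobenius and Galois equivariant isomorphism
$$\pi_n^\pris(\fX)\otimes_\fS\WW(C^\flat)\simeq\pi_n^\et(\fX_C)\otimes_{\ZZ_p}\WW(C^\flat)$$
and an exact sequence
$$0\longrightarrow\pi_n^\pris(\fX)\otimes_\fS W\longrightarrow\pi_n^\crys(X)\longrightarrow\Tor_1^\fS(\pi_{n-1}^\pris(\fX),W)\longrightarrow0.$$
\item The modules $\pi_n^\crys(X)$ and $\pi_n^\et(\fX_C)$ have the same rank, and for all $j\geq1$
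$$\ell_W\big(\pi_n^\crys(X)_{\mathrm{tors}}/p^j\big)\ \geq\ \ell_{\ZZ_p}\big(\pi_n^\et(\fX_C)_{\mathrm{tors}}/p^j\big).$$
\item If $\pi_{n-1}^\crys(X)$ and $\pi_n^\crys(X)$ are torsion free, then the $V$-module $\pi_n^\crys(X)$ is determined by the Galois lattice $\pi_n^\et(\fX_C)$.
\item If $3e(n+2)<p-1$, the $W$-modules $\pi_n^\crys(X)$ and $\pi_n^\et(\fX_C)\otimes_{\ZZ_p}W$ are isomorphic.
\end{enumerate}
\end{thm}

Points (2)--(4) are the homotopical form of the main results of \cite{BMS}. They hold with no restriction on $p$, $n$ or $e$, and so they concern torsion which is invisible in cohomology. For $\fX=\mathbb{P}^1$, point (3) bounds the $p$-torsion of every $\pi_n(S^2)$. In particular $\pi_{2p}^\crys(\mathbb{P}^1)$ has non-zero torsion. Point (5) is the analogue of the theorems of Caruso, Min and Li--Liu on cohomology \cite{Ca,Mi,LL}. We have not tried to optimize its constant.

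The proofs rest on one computation. Every $V$-module $N$ has an Eilenberg--MacLane $\delta$-algebra, and this algebra is filtered by derived divided powers of the dual of $N$, whatever $V$ is. It therefore has the same size and connectivity as the cochains on an Eilenberg--MacLane space, and the classical construction of Postnikov towers can be carried out.

\medskip

Let us finish by indicating what we borrow. For $V$ the identity, the degeneration of $\ker(F-1)$ to $\ker F$ comes from \cite{MRT,To2}, and the resulting filtration by divided powers appears for binomial rings in \cite{KSZ}. Towers of principal extensions are the method of \cite{Su,Ek}. The $\delta$-structure on prismatic cohomology is studied in \cite{Hol}, and Mondal and Reinecke propose in \cite{MR} to investigate the affine stacks of crystalline and prismatic cohomology. The deduction of (3) and (4) from (2) follows \cite{BMS}. Our results are local at $p$, and we do not treat fundamental groups or the case $H^1_{\mathrm{dR}}(X/k)\neq0$.

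\section{Recollections on derived $\delta$-rings}\label{s1}

All rings are $\ZZ_{(p)}$-algebras. Complexes are graded cohomologically, and $H_i=H^{-i}$. Operations on complexes are derived: $M^\vee=\RHom_R(M,R)$, and $M'/M$ is the cofibre of a given map $M\to M'$. Tensor products and quotients of $V$-modules are the ordinary ones unless marked $\mathbb{L}$. Questions of size are handled by universes.

Let $R$ be a $\delta$-ring. By a \emph{$\delta$-algebra} we mean a derived $\delta$-$R$-algebra in the sense of \cite{Hol,AHKN}. We write $R\{M\}$ for the free $\delta$-algebra on a complex $M$, and use the following facts from these references.

\begin{enumerate}
\item[(D1)] The forgetful functors to derived commutative algebras and to $E_\infty$-algebras are conservative and preserve limits and colimits. Extension of scalars is the tensor product, and the discrete $\delta$-algebras are the ordinary ones. In particular $C^*(X,R)=\lim_XR$ is a $\delta$-algebra, and so is the cohomology of any sheaf of ordinary $\delta$-$R$-algebras.
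\item[(D2)] There is a natural Frobenius morphism of algebras $\ph^*A\to A$, compatible with extension of scalars, which is the usual one when $A$ is discrete.
\item[(D3)] If $P$ is a bounded complex of finite projective modules in degrees $\geq0$, with associated cosimplicial module $P^\bullet$, then $R\{P\}\simeq\Tot R\{P^\bullet\}$, and each $R\{P^i\}$ is the ordinary free $\delta$-algebra.
\item[(D4)] The right adjoint of the forgetful functor to derived commutative algebras sends a discrete algebra $S$ to $\WW(S)$. Thus
$$(\Spec A)(S):=\Map_{\mathrm{DAlg}_R}(A,S)\simeq\Map_\delta(A,\WW(S)).$$
\end{enumerate}
For coconnective $A$, the functor $\Spec A$ is an affine stack in the sense of \cite{To1}; see \cite{MM}. We also use the main theorem of $p$-adic homotopy theory.
\begin{enumerate}
\item[(M)] Let $\kappa$ be an algebraically closed field of characteristic $p$, and $Y$ a simply connected space with finite mod $p$ cohomology groups. The evaluation $Y\to\Map_\kappa(C^*(Y,\kappa),\kappa)$ is a $p$-completion, both for $E_\infty$-algebras \cite{Ma,Lu1} and for derived commutative algebras \cite[\S2.5]{To1}.
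\end{enumerate}

Let $\PP^{\geq n}$ be the class of complexes represented by a K-projective complex of finite projective $R$-modules in degrees $\geq n$. These classes are stable under extensions and base change, and $\PP^{\geq a}\otimes\PP^{\geq b}\subset\PP^{\geq a+b}$. If $M$ has an exhaustive increasing filtration indexed by $\mathbb{N}$, with $\gr_i\in\PP^{\geq n_i}$, $n_i\geq n$ and $n_i\to\infty$, then $M\in\PP^{\geq n}$. Indeed, maps between K-projective complexes are chain maps, and one takes iterated cones.

Objects of $\PP^{\geq n}$ are reflexive, and their duals are $n$-connective. If $R$ is regular, every complex of projectives is K-projective. Duality then identifies $\PP^{\geq n}$ with the $n$-connective complexes having finitely generated homology modules. A $\delta$-algebra is simply connected if it is augmented and $\bar A\in\PP^{\geq2}$.

A \emph{$\ph$-complex} is a complex $M$ with a map $\Phi:\ph^*M\to M$. They form a stable $\infty$-category, with mapping spectra
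\begin{equation}\label{emap}
\fib\big(\RHom(M,M')\longrightarrow\RHom(\ph^*M,M')\big),\qquad f\mapsto\Phi'\circ\ph^*f-f\circ\Phi.
\end{equation}

\begin{df}
A \emph{Moore complex of degree $n$} is a perfect $\ph$-complex $M$ such that $M^\vee$ and $\ph^*M^\vee$ have homology only in degree $n$. A \emph{Moore approximation} in degree $n$ of a $\ph$-complex $Q$ is a morphism of $\ph$-complexes $M\to Q$, with $M$ a Moore complex of degree $n$ and $Q/M\in\PP^{\geq n+1}$.
\end{df}

Moore complexes of degree $n$ lie in $\PP^{\geq n}$. If $R$ is regular, $N\mapsto N^\vee[-n]$ is an anti-equivalence from $V$-modules to Moore complexes of degree $n$.

\begin{prop}\label{pmoore}
A Moore approximation $M\to Q$ is final among morphisms from Moore complexes of degree $n$ to $Q$. If $R$ is regular and $Q\in\PP^{\geq n}$, then it exists, and corresponds to the $V$-module $H_n(Q^\vee)$.
\end{prop}

\begin{proof}
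Let $M'$ be a Moore complex of degree $n$. The spectrum
$$\RHom(M',Q/M)\simeq\RHom((Q/M)^\vee,M'^\vee)$$
has no homotopy in degrees $\geq0$, because $(Q/M)^\vee$ is $(n+1)$-connective. The same holds for $\ph^*M'$. By \eqref{emap}, the map $\Map_\ph(M',M)\to\Map_\ph(M',Q)$ is an equivalence. For existence, note that truncation commutes with $\ph^*$ since $\ph$ is flat. We can therefore dualize $Q^\vee\to H_n(Q^\vee)[n]$, whose fibre is $(n+1)$-connective.
\end{proof}

\section{The Hilbert group of a $V$-module}

From now on $R$ is regular, unless stated otherwise. Let $M$ be a $\ph$-complex and $\iota:M\to R\{M\}$ the unit. The difference between the composite $\ph^*M\to\ph^*R\{M\}\to R\{M\}$ and $\iota\circ\Phi$ defines a morphism of $\delta$-algebras $\theta:R\{\ph^*M\}\to R\{M\}$. We put
$$U(M):=R\otimes_{R\{\ph^*M\},\theta}R\{M\}.$$
By \eqref{emap}, $\Map_\delta(U(M),A)\simeq\Map_\ph(M,A)$. So $U$ is left adjoint to the forgetful functor to $\ph$-complexes, and it commutes with colimits and base change. The map $M\to0$ gives an augmentation of $U(M)$.

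\begin{lem}\label{lfree}
Let $P$ be a finite projective module with a map $\Phi:\ph^*P\to P$. Then $U(P)$ is discrete. It has a natural exhaustive increasing filtration, stable under Frobenius, with $\gr_dU(P)=\Gamma^d(P)$ and Frobenius $\Gamma^d(\Phi)$. If $P$ is free, $\theta$ is faithfully flat.
\end{lem}

\begin{proof}
We have $R\{P\}[1/p]=\Sym(\bigoplus_{j\geq0}\ph^{j*}P)[1/p]$. Give $\ph^{j*}P$ the weight $p^j$. This grading restricts to $R\{P\}$, which is generated by the homogeneous elements $\delta^j(x)$, $x\in P$. Grade $R\{\ph^*P\}$ in the same way, with $\ph^*P$ in weight $p$, and filter both rings by weight. The map $\theta$ is filtered, and $\gr\theta$ is the map $\theta_0$ obtained for $\Phi=0$.

For $P=R$, the map $\theta_0$ represents $F:\WW\to\WW$. It is faithfully flat \cite[Lemma~2.11]{BS1}, and the ring of functions on $\ker F$ is the divided power algebra on the first coordinate \cite[Variant~3.4.12]{BL}. Taking tensor products and retracts, we find for every $P$ that $R\otimes_{R\{\ph^*P\},\theta_0}R\{P\}$ is discrete, and is the subring $\Gamma(P)$ of $\Sym(P)[1/p]$.

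Now form the derived tensor product defining $U(P)$ in filtered algebras. Its associated graded is $\Gamma(P)$, so each $\Fil_dU(P)$ is discrete and projective. Moreover $U(P)[1/p]=\Sym(P)[1/p]$, and $\Fil_dU(P)$ consists of the elements of degree $\leq d$. The Frobenius is the restriction of $\Sym(\Phi)$, which proves the assertion on Frobenius.

If $P$ is free, lift a homogeneous basis of $\Gamma(P)$ to $R\{P\}$. By flatness and the graded Nakayama lemma we get a basis over $R\{\ph^*P\}$ acting through $\theta_0$. The filtration shows that it is also a basis for $\theta$.
\end{proof}

Let $N$ be a $V$-module and $B$ an ordinary $\delta$-algebra. The Frobenius of $B$ induces an additive map $F:N\otimes_RB\to\ph^*N\otimes_RB$. If $B$ is flat over $R$, then \eqref{emap} gives
\begin{equation}\label{epoints}
\Map_\delta\big(U(N^\vee[-n]),B\big)\simeq\Omega^{\infty-n}\fib\big(F-V:N\otimes_RB\to\ph^*N\otimes_RB\big).
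\end{equation}

\begin{df}
The \emph{Hilbert group} $\HH(N)$ of a $V$-module $N$ is the kernel of
$$F-V:N\otimes_R\WW\longrightarrow\ph^*N\otimes_R\WW$$
in fpqc sheaves on flat $R$-algebras.
\end{df}

For $N=R=\ZZ_{(p)}$ and $V=1$ this is To\"en's group $\HH$ over $\ZZ_{(p)}$; see \cite[\S2]{To2}.

\begin{prop}\label{philb}
If $S$ is a flat $R$-algebra, then $\WW(S)$ is flat over $R$. For every $V$-module $N$, the morphism of sheaves $F-V$ is an epimorphism.
\end{prop}

\begin{proof}
The kernel of $\WW_{i+1}(S)\to\WW_i(S)$ is $S$, with $R$ acting through $\ph^i$, and so is flat. Thus $\WW(S)$ is the limit of a surjective tower of flat modules. Such a limit is flat because $R$ is noetherian.

Choose a surjection $P\to N$ with $P$ finite free, and lift $V$ to $P$. It is enough to treat $P$. By (D4), $F-V$ is then represented by the map $\theta$ attached to $P^\vee$, which is faithfully flat by Lemma \ref{lfree}.
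\end{proof}

\section{The algebra of $K(N,n)$}

Formula \eqref{epoints} says that $U(N^\vee[-n])$ plays the role of an Eilenberg--MacLane space $K(N,n)$. The following proposition describes its cohomology.

\begin{prop}\label{pEM}
Let $M$ be a perfect $\ph$-complex in $\PP^{\geq0}$. Then $U(M)$ has an exhaustive increasing filtration by $\ph$-complexes, with $\Fil_1=R\oplus M$ and $\gr_d=L\Gamma^d(M)$. If $M\in\PP^{\geq n}$ with $n\geq2$, then $L\Gamma^d(M)\in\PP^{\geq n+2d-2}$ for $d\geq1$, and hence
$$\bar U(M)/M\in\PP^{\geq n+2}.$$
\end{prop}

\begin{proof}
Represent $M$ by a bounded complex of finite projective modules in degrees $\geq0$, and $\Phi$ by a chain map. Let $(P^\bullet,\Phi)$ be the associated cosimplicial object. We claim that the natural map
\begin{equation}\label{etot}
U(M)\longrightarrow\Tot U(P^\bullet)
\end{equation}
is an equivalence. By (D3), its source is $R\otimes_{\Tot R\{\ph^*P^\bullet\}}\Tot R\{P^\bullet\}$, so the weight filtrations make it a filtered map. Both filtrations are exhaustive, since $\Tot$ commutes with filtered colimits of discrete cosimplicial modules.

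Let $I^\bullet$ be the augmentation ideal of $R\{\ph^*P^\bullet\}$, and compute the tensor products on both sides by normalized bar constructions. As $I^\bullet$ has positive weights, only the terms $(I^\bullet)^{\otimes s}\otimes R\{P^\bullet\}$ with $s\leq w$ contribute to $\Fil_w$. On each of them, $\Tot$ commutes with the tensor product by the Eilenberg--Zilber theorem. Since $\Tot$ is exact, \eqref{etot} is an equivalence on each $\Fil_w$. This proves the claim, and Lemma \ref{lfree} gives the filtration.

The complex $L\Gamma^d(M)=\Tot\Gamma^d(P^\bullet)$ is perfect and dual to $L\Sym^d(M^\vee)$. The $d$-th derived symmetric power of an $n$-connective complex, $n\geq2$, is $(n+2d-2)$-connective \cite[Prop.~25.2.4.1]{Lu2}. This gives the estimates.
\end{proof}

When Frobenius is the identity we recover the usual cochains, by To\"en's theorem.

\begin{cor}\label{cEM}
Let $\pi$ be a finitely generated abelian group and $n\geq2$. Make $\pi\otimes R$ a $V$-module by the canonical isomorphism $\pi\otimes R\simeq\ph^*(\pi\otimes R)$. There is an equivalence of augmented $\delta$-algebras
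$$U\big((\pi\otimes^{\mathbb{L}}R)^\vee[-n]\big)\simeq C^*(K(\pi,n),R).$$
\end{cor}

\begin{proof}
Note that $\pi\otimes^{\mathbb{L}}R=\pi\otimes R$, as $R$ is torsion free. By base change we may take $R=\ZZ_{(p)}$. For $\pi=\ZZ$, the simplicial scheme $\Spec U(P^\bullet)$ in \eqref{etot} is the standard model of $K(\HH,n)$. Evaluation at integer points is a morphism of cosimplicial $\delta$-rings from $U(P^\bullet)$ to the cochains of $K(\ZZ,n)$. It is a quasi-isomorphism by \cite[Cor.~3.4]{To2}.

The space $K(\ZZ/r,n)$ is the fibre of multiplication by $r$ on $K(\ZZ,n+1)$. The case $\pi=\ZZ/r$ therefore follows from the Eilenberg--Moore theorem \cite[Thm.~A.1]{To2}, because $U$ preserves pushouts. The K\"unneth formula gives the general case.
\end{proof}

\section{Homotopy modules and homotopy sheaves}

Let $B\to A$ be a morphism of $\delta$-algebras and $M\to A/B$ a morphism of $\ph$-complexes. It gives a map $M[-1]\to B$ with a null-homotopy in $A$, and hence a factorization
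$$B\longrightarrow B[M]:=B\otimes_{U(M[-1])}R\longrightarrow A.$$
For any factorization $B\to D\to A$, morphisms $B[M]\to D$ under $B$ and over $A$ correspond to lifts of $M\to A/B$ to $D/B$.

\begin{lem}\label{lcell}
\begin{enumerate}
\item Given $M_1\to M_2\to A/B$, we have $B[M_2]\simeq B[M_1][M_2/M_1]$, for the map $M_2/M_1\to(A/B)/M_1\to A/B[M_1]$.
\item Suppose that $B\to A$ is a morphism of simply connected $\delta$-algebras, and that $M\in\PP^{\geq n}$ is perfect, with $n\geq2$. Then $(B[M]/B)/M\in\PP^{\geq n+2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a lift of $M_1$ to $D/B$, that is, a morphism $B_1=B[M_1]\to D$. The map $D/B\to A/B$ is the pullback of $D/B_1\to A/B_1$, and $M_1\to D/B_1$ is canonically zero. So extensions of the lift to $M_2$ correspond to lifts of $M_2/M_1\to A/B_1$ to $D/B_1$. The two algebras thus have the same universal property.

(2) Put $U=U(M[-1])$. Then $B[M]/B=B\otimes_U\bar U[1]$. Its bar filtration has graded pieces $B\otimes(\bar U[1])^{\otimes s}$, $s\geq1$, and the map from $M$ factors through the summand $\bar U[1]$ of the first piece. By Proposition \ref{pEM}, $\bar U[1]\in\PP^{\geq n}$ and $\bar U[1]/M\in\PP^{\geq n+2}$. The other summand $\bar B\otimes\bar U[1]$ lies in $\PP^{\geq n+2}$. The pieces with $s\geq2$ lie in $\PP^{\geq sn}$, and $sn\geq n+2$.
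\end{proof}

\begin{df}\label{dtower}
A \emph{Postnikov tower} of an augmented $\delta$-algebra $A$ is a sequence
$$R=A_1\longrightarrow A_2\longrightarrow\cdots\longrightarrow A$$
with $A_n=A_{n-1}[M_n]$, where $M_n\to A/A_{n-1}$ is a Moore approximation in degree $n$. The $n$-th \emph{homotopy module} of $A$ is $\pi_n(A):=H_n(M_n^\vee)$.
\end{df}

\begin{thm}\label{ttower}
A simply connected $\delta$-algebra $A$ has a unique and functorial Postnikov tower. Each $A_n$ is simply connected, $A/A_n\in\PP^{\geq n+1}$, and $A\simeq\colim A_n$. On flat $R$-algebras, $\Spec A$ is simply connected as an fpqc sheaf, and
$$\pi_n(\Spec A)\simeq\HH(\pi_n(A)).$$
\end{thm}

\begin{proof}
Uniqueness and functoriality follow by induction from Proposition \ref{pmoore}. Suppose that $A_{n-1}$ is simply connected and that $Q=A/A_{n-1}\in\PP^{\geq n}$, as is the case for $n=2$. The same proposition provides $M_n$. Then $A/A_n$ is the cofibre of
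$$(A_n/A_{n-1})/M_n\longrightarrow Q/M_n.$$
The source lies in $\PP^{\geq n+2}$ by Lemma \ref{lcell}, and the target lies in $\PP^{\geq n+1}$. So $A_n$ is simply connected and $A/A_n\in\PP^{\geq n+1}$. It follows that $\colim A_n\simeq A$.

Put $N_n=\pi_n(A)$, $Y_n=\Spec A_n$ and $Y=\Spec A$. For a flat $R$-algebra $S$ we have $Y(S)=\lim Y_n(S)$ and fibre sequences
\begin{equation}\label{efib}
Y_n(S)\longrightarrow Y_{n-1}(S)\longrightarrow\Map_\delta\big(U(N_n^\vee[-n-1]),\WW(S)\big).
\end{equation}
By \eqref{epoints} and Proposition \ref{philb}, the last space has at most two non-zero homotopy groups: the kernel of $F-V$ in degree $n+1$, and its cokernel in degree $n$. Hence $\pi_iY(S)=\pi_iY_n(S)$ for $n\geq i+2$. The cokernels vanish after sheafification, again by Proposition \ref{philb}. The long exact sequences then show that the homotopy sheaves of $Y_n$ are $\HH(N_i)$ for $2\leq i\leq n$ and are trivial otherwise.
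\end{proof}

This proves point (1) of Theorem \ref{tA}. Point (3) follows from the construction. If $\bar A\in\PP^{\geq n}$, then $A_{n-1}=R$ and $\pi_n(A)=H_n(\bar A^\vee)$. A morphism inducing isomorphisms on homotopy modules induces equivalences on all the $M_n$, and so on all the $A_n$.

\begin{rmk}\label{rflat}
Definition \ref{dtower} makes sense over any $\delta$-ring, and by Proposition \ref{pmoore} the tower is unique and functorial whenever it exists. If $R$ is regular and $R\to R'$ is any flat morphism of $\delta$-rings, base change preserves Moore approximations. So $A_\bullet\otimes_RR'$ is the Postnikov tower of $A\otimes_RR'$, and $\pi_n(A\otimes_RR')=\pi_n(A)\otimes_RR'$.
\end{rmk}

\begin{cor}
Point $(2)$ of Theorem \ref{tA} holds.
\end{cor}

\begin{proof}
Let $X_n$ be the Postnikov sections of $X$, and write $C^*(-)$ for $C^*(-,R)$. The space $X_n$ is the fibre of a map $X_{n-1}\to K(\pi_n(X),n+1)$. By Eilenberg--Moore and Corollary \ref{cEM}, $C^*(X_n)=C^*(X_{n-1})[M]$ for a morphism
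$$M=(\pi_n(X)\otimes R)^\vee[-n]\longrightarrow Q=C^*(X)/C^*(X_{n-1}).$$
Since $X\to X_n$ is $(n+1)$-connected, $C^*(X)/C^*(X_n)\in\PP^{\geq n+1}$. With Lemma \ref{lcell} this gives $Q/M\in\PP^{\geq n+1}$. So $C^*(X_\bullet)$ is the Postnikov tower. The resulting isomorphism $H_n(Q^\vee)=H_{n+1}(X_{n-1},X;R)\simeq\pi_n(X)\otimes R$ is that of the relative Hurewicz theorem.

If $R$ is a field, it has characteristic zero, and $U(M)=\Sym(M)$ by Proposition \ref{pEM}. Then $A_n$ is obtained from $A_{n-1}$ by adjoining generators $\pi_n(A)^\vee$ in degree $n$. Their differentials are decomposable for reasons of degree, so we obtain the minimal model.
\end{proof}

We now come to base change, which is point (4) of Theorem \ref{tA}. The Postnikov tower is not preserved by a non-flat base change, but we can interlace the two towers.

\begin{prop}\label{pbc}
Let $R\to R'$ be a morphism of regular $\delta$-rings of flat dimension $\leq1$, and let $A$ be simply connected over $R$. There are exact sequences of $V$-modules
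$$0\to\pi_n(A)\otimes_RR'\to\pi_n(A\otimes_RR')\to\Tor_1^R(\pi_{n-1}(A),R')\to0.$$
\end{prop}

\begin{proof}
Write $A'$, $A'_n$ and $M'_n$ for the base changes of $A$, $A_n$ and $M_n$, and let $D_\bullet$ be the Postnikov tower of $A'$. The dual of $M'_n$ is $(\pi_n(A)\otimes^{\mathbb{L}}_RR')[n]$. Truncating it gives a cofibre sequence of $\ph$-complexes over $R'$
$$L_n\longrightarrow M'_n\longrightarrow T_{n+1},$$
where $L_n$ is the Moore complex of degree $n$ of $\pi_n(A)\otimes_RR'$, and $T_{n+1}$ is the Moore complex of degree $n+1$ of $\Tor_1^R(\pi_n(A),R')$. The map $L_n\to A'/A'_{n-1}$ is a Moore approximation.

We prove by induction that $A'_{n-1}\simeq D_{n-1}[T_n]$ over $A'$, for some morphism $T_n\to Q:=A'/D_{n-1}$. This is clear for $n=2$, with $T_2=0$. Assume it for $n$, and let $G\to Q$ be the Moore approximation, so that $G^\vee=\pi_n(A')[n]$. By Proposition \ref{pmoore}, $T_n\to Q$ factors through $G$. Consider
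$$G/T_n\longrightarrow Q/T_n\longrightarrow A'/A'_{n-1}.$$
Both maps have cofibre in $\PP^{\geq n+1}$, the second by Lemma \ref{lcell}(2). Since $A'/A'_{n-1}\in\PP^{\geq n}$, we get $G/T_n\in\PP^{\geq n}$.

The dual of $G/T_n$ is the fibre of $\pi_n(A')[n]\to\Tor_1^R(\pi_{n-1}(A),R')[n]$, and we have just seen that it is $n$-connective. So this map of modules is surjective, and $G/T_n$ is the Moore complex of its kernel. Thus $G/T_n$ is a Moore approximation of $A'/A'_{n-1}$, and is therefore equivalent to $L_n$. This is the exact sequence in degree $n$. Finally, Lemma \ref{lcell}(1) gives
$$D_n=D_{n-1}[G]\simeq A'_{n-1}[L_n],\qquad A'_n=A'_{n-1}[M'_n]\simeq A'_{n-1}[L_n][T_{n+1}]\simeq D_n[T_{n+1}],$$
which completes the induction.
\end{proof}

Two more properties will be needed in the next section.

\begin{prop}\label{piso}
Let $A$ be simply connected and $f\in R$. If $\ph^*A\to A$ becomes an equivalence after inverting $f$, then so does $V:\pi_n(A)\to\ph^*\pi_n(A)$, for every $n$.
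\end{prop}

\begin{proof}
The $\ph$-complexes with this property are stable under shifts, colimits and tensor products, and the perfect ones are stable under $L\Gamma^d$. Suppose that $A_{n-1}$ has the property. Then so does $A/A_{n-1}$, and so does $M_n$, because duality and truncation commute with localization here. By Proposition \ref{pEM} the property passes to $U(M_n[-1])$, and by the bar filtration to $A_n$.
\end{proof}

Let $\kappa$ be an algebraically closed field of characteristic $p$ and $N$ a $V$-module over $\WW(\kappa)$. By Lang's theorem, $F-V:N\to\ph^*N$ is surjective. We denote its kernel by $N^{V=1}$. This is a finitely generated $\ZZ_p$-module, and $N=N^{V=1}\otimes_{\ZZ_p}\WW(\kappa)$ when $V$ is bijective.

\begin{prop}\label{ppoints}
Let $A$ be simply connected over $\WW(\kappa)$. Then $\pi_n((\Spec A)(\kappa))\simeq\pi_n(A)^{V=1}$. If the Frobenius of $A$ is an equivalence, then so is the natural map
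$$(\Spec A)(\kappa)\longrightarrow\Map_{E_\infty,\kappa}(A/p,\kappa).$$
\end{prop}

\begin{proof}
The sequences \eqref{efib} hold for $S=\kappa$. By \eqref{epoints} with $B=\WW(\kappa)$, their last term is $K(\pi_n(A)^{V=1},n+1)$. This gives the first assertion.

In the second, both sides send colimits in $A$ to limits, so it is enough to treat $U(M_n[-1])$. By Proposition \ref{piso}, $V$ is bijective on $\pi_n(A)$. Hence $\pi_n(A)\simeq\pi\otimes\WW(\kappa)$ for some finitely generated abelian group $\pi$. By Corollary \ref{cEM}, $U(M_n[-1])/p\simeq C^*(K(\pi,n+1),\kappa)$, and (M) applies.
\end{proof}

\section{Crystalline and prismatic homotopy groups}

For a connected proper scheme $Z$ over an algebraically closed field with $H^1_\et(Z,\FF_p)=0$, let $\Pi(Z)$ be the limit of the pro-$p$ completion of its \'etale homotopy type. It is a simply connected $p$-complete space with cochain algebra $R\Gamma_\et(Z,\FF_p)$ \cite{AM,Lu1}, and $\pi_n^\et(Z)=\pi_n\Pi(Z)$.

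The prismatic cohomology $R\Gamma_\pris(Z/B)$ over a bounded prism $(B,I)$ is the cohomology of a sheaf of $\delta$-rings, so it is a $\delta$-algebra. We use the following results of \cite[Thm.~1.8]{BS1}, for $Z$ smooth and proper over $B/I$.
\begin{enumerate}
\item[(P1)] It is a perfect complex and commutes with base change of prisms. Its Frobenius is an equivalence after inverting $I$.
\item[(P2)] For $(B,I)=(W,(p))$, one has $\ph^*R\Gamma_\pris(Z/W)\simeq R\Gamma_\crys(Z/W)$ as $E_\infty$-algebras with Frobenius.
\item[(P3)] For $B=A_{\inf}=\WW(\OO_C^\flat)$, one has $R\Gamma_\et(Z_C,\FF_p)\simeq\big((R\Gamma_\pris(Z/B)/p)[1/I]\big)^{\ph=1}$ as $E_\infty$-algebras.
\end{enumerate}
The base change maps come from morphisms of sites, so they are morphisms of $\delta$-algebras. We give $R\Gamma_\crys$ the $\delta$-structure provided by (P2).

Let $X$ and $\fX$ be as in Theorem \ref{tB}. We have $\ph(u)=u^p$ in $\fS$, and the ideal of the prism is generated by an Eisenstein polynomial $E$ of degree $e$. We map $\fS$ to $W$ by $u\mapsto0$ and by Frobenius on coefficients. We map it to $A_{\inf}\subset\WW(C^\flat)$ by sending $u$ to the Teichm\"uller lift of a compatible system of $p$-power roots of the uniformizer. The $\delta$-rings $W$, $\fS$ and $\WW(C^\flat)$ are regular. The map $\fS\to W$ has flat dimension one. The map $\fS\to\WW(C^\flat)$ is flat, since it factors through the discrete valuation ring $\fS_{(p)}$.

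The base point gives augmentations of $R\Gamma_\crys(X/W)$ and $R\Gamma_\pris(\fX/\fS)$. Their augmentation ideals are perfect complexes over local rings, whose fibres at the closed point compute the reduced de Rham cohomology of $X$. This vanishes in degrees $\leq1$, so both algebras are simply connected.

\begin{df}
We put $\pi_n^\crys(X)=\pi_n(R\Gamma_\crys(X/W))$ and $\pi_n^\pris(\fX)=\pi_n(R\Gamma_\pris(\fX/\fS))$.
\end{df}

By Theorem \ref{tA}, $\pi_n^\crys(X)[1/p]$ is the $n$-th homotopy group, in Sullivan's sense, of the rational crystalline cochain algebra.

\begin{prop}\label{punit}
If $k$ is algebraically closed, then $\pi_n^\crys(X)^{V=1}\simeq\pi_n^\et(X)$.
\end{prop}

\begin{proof}
Consider the morphism of derived commutative $k$-algebras
$$R\Gamma_\et(X,\FF_p)\otimes k\longrightarrow R\Gamma_\crys(X/W)/p.$$
The Frobenius of de Rham cohomology factors through $H^*(X,\OO)$. By Artin--Schreier theory, our morphism is therefore, on cohomology, the inclusion of the part where Frobenius is bijective. In particular $H^1_\et(X,\FF_p)=0$, and the morphism becomes an equivalence after taking the colimit along Frobenius. As $k$ is perfect, it induces an equivalence on spaces of morphisms to $k$. By (M), $(\Spec R\Gamma_\crys(X/W))(k)\simeq\Pi(X)$, and Proposition \ref{ppoints} concludes.
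\end{proof}

For the rest of this section we write $A=R\Gamma_\pris(\fX/\fS)$ and $N_n=\pi_n^\pris(\fX)$. As in \cite{BMS}, a Breuil--Kisin module is a finitely generated $\fS$-module $N$ with an isomorphism $\ph^*N[1/E]\simeq N[1/E]$.

\begin{prop}\label{pcomp}
Point $(2)$ of Theorem \ref{tB} holds.
\end{prop}

\begin{proof}
By (P1) and Proposition \ref{piso}, $(N_n,V^{-1})$ is a Breuil--Kisin module. By (P1) and (P2), $A\otimes_\fS W\simeq R\Gamma_\crys(X/W)$, so the exact sequence is that of Proposition \ref{pbc}.

Put $A'=A\otimes_\fS\WW(C^\flat)$. Its Frobenius is an equivalence, because $E$ is invertible in $\WW(C^\flat)$. By (P1), (P3) and Lang's theorem, $A'/p\simeq R\Gamma_\et(\fX_C,\FF_p)\otimes C^\flat$ as $E_\infty$-algebras. In particular $H^1_\et(\fX_C,\FF_p)=0$. Proposition \ref{ppoints} and (M) now give
$$(\Spec A')(C^\flat)\simeq\Pi(\fX_C),\qquad\pi_n(A')^{V=1}\simeq\pi_n^\et(\fX_C).$$
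We have $\pi_n(A')=N_n\otimes_\fS\WW(C^\flat)$ by Remark \ref{rflat}, and $V$ is bijective on this module. This gives the comparison isomorphism. The Galois group acts on $A'=R\Gamma_\pris(\fX_{\OO_C}/A_{\inf})\otimes\WW(C^\flat)$, and hence on $\pi_n(A')$. All the maps used are natural, so the isomorphism is equivariant.

Finally, the prism $\fS$ covers the final object of the absolute prismatic topos of $\OO_K$ \cite[\S2]{BS2}. Let $\fS^\bullet$ be its \v Cech nerve. Each coprojection $\fS\to\fS^i$ is $(p,E)$-completely flat, and so is flat because $\fS$ is noetherian and $\fS^i$ is complete \cite{Ye}. The prismatic cohomology of $\fX$ over $\fS^i$ is the base change of $A$ along any coprojection. By Remark \ref{rflat} it has a unique Postnikov tower, and these towers are compatible with base change along the cosimplicial maps. Thus the perfect complex $N_n=M_n^\vee[-n]$ has a descent datum compatible with $V$, and defines an $F$-crystal.
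\end{proof}

If $L$ is a finitely generated $\fS$-module killed by a power of $p$, then
\begin{equation}\label{elength}
\ell_W(L/u)-\ell_W(L[u])=\ell\big(L\otimes_\fS\WW(C^\flat)\big).
\end{equation}
Indeed both sides are additive, and they agree on $k[[u]]$ and on $k$.

\begin{cor}
Points $(3)$ and $(4)$ of Theorem \ref{tB} hold.
\end{cor}

\begin{proof}
A Breuil--Kisin module becomes free after inverting $p$ \cite[Prop.~4.3]{BMS}. The equality of ranks follows from this and Proposition \ref{pcomp}. For an inclusion $L'\subset L$ of finitely generated $W$-modules one has $\ell(L'/p^j)\leq\ell(L/p^j)$. Applying \eqref{elength} to $N_n/p^j$, we get
\begin{equation}\label{eineq}
\ell(\pi_n^\crys(X)/p^j)\ \geq\ \ell(N_n/(u,p^j))\ \geq\ \ell(\pi_n^\et(\fX_C)/p^j).
\end{equation}
Subtracting $j$ times the common rank gives (3).

If $\pi_n^\crys(X)$ is torsion free of rank $r$, then so is $N_n/u$. The module $N_n$ then has rank $r$ and is generated by $r$ elements, so it is free. If $\pi_{n-1}^\crys(X)$ is also torsion free, then $N_{n-1}$ is free too, and $\pi_n^\crys(X)=N_n\otimes_\fS W$. The \'etale realization is fully faithful on finite free Breuil--Kisin modules \cite[Prop.~2.1.12]{Ki}, so $\pi_n^\et(\fX_C)$ determines $N_n$. This proves (4).
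\end{proof}

It remains to treat small ramification. By \eqref{elength}, the next proposition makes both inequalities in \eqref{eineq} equalities, for all $j$. This proves point (5) of Theorem \ref{tB}.

\begin{prop}
If $3e(n+2)<p-1$, then $N_m$ and all the $N_m/p^j$ have no $u$-torsion, for $m\leq n$.
\end{prop}

\begin{proof}
We use the classes $\cA_a\subset\cA$ of Lemma \ref{lapp}, with $h=3(n+2)$. By \cite[Cor.~15.5]{BS1}, the Frobenius of the truncation $\tau^{\leq i+1}$ of the prismatic complex of sheaves has an inverse up to $E^{i+1}$. This truncation computes $H^i(A/p)$, which therefore has height $\leq i+1$. Hence
\begin{equation}\label{eA}
H^i(\bar A/p)\in\cA_{3(i-1)}\qquad(2\leq i\leq n+3).
\end{equation}
We prove the proposition by induction on $m$, together with the following assertion.
\begin{enumerate}
\item[$(*_m)$] $H^i(M_m/p)$ lies in $\cA_{3(i-1)}$ for $i\in\{m,m+1\}$, and vanishes otherwise.
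\end{enumerate}

\emph{The algebra $B=A_{m-1}$.} By the bar filtrations and Proposition \ref{pEM}, the $\ph$-complex $\bar B$ is a finite iterated extension of objects of $\PP^{\geq m+5}$ and of tensor products of complexes $L\Gamma^d(M_j[-1])[1]$, with $j<m$ and $d\geq1$. If some $d\geq p$, the product lies in $\PP^{\geq2p}\subset\PP^{\geq m+5}$. Otherwise it is a Frobenius equivariant direct summand of
$$M_{j_1}\otimes\cdots\otimes M_{j_t}[-c],\qquad c\geq0.$$
For $t=1$ it is one of the $M_j$, whose mod $p$ cohomology lies in $\cA$ and in degrees $\leq m$. For $t\geq2$ and $i\leq m+4$, its mod $p$ cohomology in degree $i$ lies in $\cA_{3(i-2)}$, by the assertions $(*_j)$, the K\"unneth formula and Lemma \ref{lapp}(2). By Lemma \ref{lapp}(4), $H^i(\bar B/p)$ lies in $\cA$ for $i\leq m+3$, and in $\cA_{3(i-2)}$ for $m+1\leq i\leq m+3$.

\emph{The module $N_m$.} Put $Q=A/B$. The long exact sequence and \eqref{eA} give $H^i(Q/p)\in\cA_{3(i-1)}$ for $m\leq i\leq m+2$. Filtering by powers of $p$ and using Lemma \ref{lapp}(4), we find $H^{m+1}(Q/p^j)\in\cA$. This module has no $u$-torsion, so $H^m(Q/p^j)/u\simeq H^m(Q/(p^j,u))$. Since $N_m$ is the lowest homology of $Q^\vee$, this reads
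$$\Hom(N_m,\fS/p^j)/u\simeq\Hom(N_m,\fS/(p^j,u)).$$
The right side has the length of $N_m/(u,p^j)$. By \eqref{elength}, the left side has the length of $(N_m/p^j)\otimes\WW(C^\flat)$. Applying \eqref{elength} again, we see that $N_m/p^j$ has no $u$-torsion. By Krull's intersection theorem, neither does $N_m$.

\emph{The assertion $(*_m)$.} The modules $N_m/p$ and $N_m[p]$ are now free over $k[[u]]$, so $M_m/p$ has cohomology only in degrees $m$ and $m+1$. As $Q/M_m\in\PP^{\geq m+1}$, we have $H^m(M_m/p)=H^m(Q/p)$. Moreover $H^{m+1}(M_m/p)$ is the kernel of a map from $H^{m+1}(Q/p)$ to $H^{m+1}((Q/M_m)/p)$, and the latter module is free over $k[[u]]$. Lemma \ref{lapp}(3) concludes.
\end{proof}

\appendix

\section{Frobenius modules of small height}

We collect the semilinear algebra used in the last proof. The arguments are standard in the theory of Breuil--Kisin modules. A \emph{$\ph$-module} is a finitely generated $\fS$-module $L$ with a map $\Phi:\ph^*L\to L$. They form an abelian category. We say that $L$ has \emph{height $\leq a$} if it is killed by $p$ and there is a linear map $\Psi:L\to\ph^*L$ with $\Phi\Psi=u^{ea}$ and $\Psi\Phi=u^{ea}$. If $L$ is free over $k[[u]]$, this means that $u^{ea}$ kills the cokernel of $\Phi$.

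\begin{lem}\label{lapp}
Let $eh<p-1$. There are classes of $\ph$-modules without $u$-torsion $\cA_a\subset\cA$, increasing with $a\leq h$, with the following properties.
\begin{enumerate}
\item $\cA$ is stable under kernels, cokernels and extensions. Each $\cA_a$ is a Serre subcategory of $\cA$, and contains the modules of height $\leq a$.
\item If $L\in\cA_a$ and $L'\in\cA_b$ are killed by $p$ and $a+b\leq h$, then $L\otimes L'\in\cA_{a+b}$.
\item The kernel of a morphism from an object of $\cA_a$ to a $\ph$-module free over $k[[u]]$ lies in $\cA_a$.
\item Suppose that a $\ph$-complex has a finite filtration whose graded pieces have $H^i\in\cA$ for $i\leq r+1$. Then its own $H^i$ lies in $\cA$ for $i\leq r$, and lies in $\cA_a$ if the $H^i$ of all the graded pieces do.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be a $\ph$-module of finite length over $k[[u]]$ such that $u^{eh}$ kills $\ker\Phi$. If $u^b$ generates the annihilator of $T$, then $u^{pb}$ generates that of $\ph^*T$. So $pb\leq b+eh$, which forces $T=0$. Applying this to the torsion submodule, we see that modules of height $\leq h$ are free over $k[[u]]$.

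A saturated $\ph$-submodule of a module of height $\leq a$ has height $\leq a$, and so does the quotient, because the cokernels of $\Phi$ form a short exact sequence. Call a non-zero module of height $\leq h$ \emph{simple} if it has no proper non-zero saturated $\ph$-submodule. Let $\cA$ be the class of iterated extensions of simple modules, and $\cA_a$ the class of iterated extensions of those of height $\leq a$.

Let $S$ be simple and $L$ a $\ph$-module free over $k[[u]]$. We claim that a non-zero morphism $S\to L$ is injective with saturated image. Its kernel is saturated, hence zero. Let $S'$ be the saturation of the image and $T=S'/S$. By the snake lemma, the kernel of $\Phi$ on $T$ embeds in the cokernel of $\Phi$ on $S$, so $T=0$ by the first paragraph.

In particular, a non-zero morphism between simple modules is an isomorphism. By \cite[Thm.~1.2]{Ri}, the iterated extensions of such a family of objects form an exact abelian subcategory, whose simple objects are the given ones. This proves (1). Point (2) holds because heights add under tensor products.

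For (3), use induction on the length in $\cA$. Let $L'\to L$ be the morphism and $S\subset L'$ a simple subobject. If $S$ maps to zero, pass to $L'/S\to L$. Otherwise pass to $L'/S\to L/S$, which has the same kernel and whose target is free by the claim.

For (4), write the pages of the spectral sequence in total degree $i$ as $Z_s^i/B_s^i$, with $B_s^i\subset Z_s^i\subset E_1^i$. The differential gives a morphism $Z_s^i\to E_1^{i+1}/B_s^{i+1}$, with kernel $Z_{s+1}^i$ and image $B_{s+1}^{i+1}/B_s^{i+1}$. By (1) and induction on $s$, the modules $Z_s^i$ for $i\leq r$ and $B_s^i$ for $i\leq r+1$ lie in $\cA$. So $E_\infty^i$ is a subquotient in $\cA$ of $E_1^i$ for $i\leq r$.
\end{proof}

\end{document}
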